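\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\aff}{\mathfrak{aff}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hop}{\mathcal{H}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\dd}{\operatorname{d}}
\newcommand{\Lie}{\operatorname{L}}

\title{Smooth Linearization of Poisson Structures with Affine Isotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Lie algebra $\aff(n,\R)$ of affine transformations is smoothly nondegenerate in the sense of Weinstein for every $n$, although its Levi factor is smoothly degenerate for $n\geq2$. The same holds for $\aff(n,\C)$ and for all direct sums of these algebras. As a consequence, a Poisson manifold is linearizable around every embedded symplectic leaf with such an isotropy algebra. The proof combines a coupling decomposition of $\aff(n)^*$ with the transversality of the modular vector field to the singular leaves. This gives a homotopy formula by differential operators, to which the Nash--Moser method applies.
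\end{abstract}

\noindent\emph{2020 Mathematics Subject Classification:} 53D17; 58K50; 17B56.

\section{Introduction}

At a point where a Poisson structure vanishes, its linear part is the linear Poisson structure on the dual of a Lie algebra $\g$, the isotropy algebra of the point. Following Weinstein \cite{We83}, one calls $\g$ \emph{nondegenerate} if every Poisson structure with this linear part is locally isomorphic to it. There are formal, analytic and smooth versions of this property, and deciding which Lie algebras have it is the linearization problem of Poisson geometry \cite{FM,DZbook}.

The semisimple case shows that the smooth version is quite different from the other two. Every semisimple Lie algebra is formally \cite{We83} and analytically \cite{Co84} nondegenerate. Smooth nondegeneracy holds for the compact ones \cite{Co85} and for $\mathfrak{sl}(2,\C)$ \cite{MaZe}. It fails for $\mathfrak{sl}(2,\R)$ \cite{We83} and for every semisimple algebra of real rank at least two \cite{We87}.

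Among non-semisimple algebras, the basic family is $\aff(n)=\mathfrak{gl}(n)\ltimes\R^n$. Dufour and Zung \cite{DZ02} proved in 2002 that $\aff(n)$ is formally and analytically nondegenerate. In the smooth category, nondegeneracy is classical for $\aff(1)$, and it holds for direct sums of copies of $\aff(1)$ by work of Dufour and Molinier \cite{DM}. To our knowledge, the smooth problem has remained open for every $n\geq2$. The proof in \cite{DZ02} starts from an analytic Levi decomposition, whose smooth counterpart \cite{MoZu} requires a compact Levi factor. Here the Levi factor is $\mathfrak{sl}(n,\R)$, which is itself smoothly degenerate.

In this paper we solve the smooth problem. We say that a real Lie algebra is of \emph{affine type} if it is a finite direct sum of algebras $\aff(n,\R)$ and $\aff(n,\C)$, with arbitrary values of $n$. We prove that every Lie algebra of affine type is smoothly nondegenerate (Theorem \ref{thm:main}), and we compute the smooth Poisson cohomology of its dual (Corollary \ref{cor:cohomology}). More generally, formal linearizability implies smooth linearizability whenever the linear part is holonomic (Theorem \ref{thm:holonomic}). We also show that a Poisson manifold is isomorphic to its linearized coupling model around any embedded leaf whose isotropy is of affine type (Theorem \ref{thm:leaf}). No compactness, integrability or topological condition on the leaf is needed, in contrast with the normal form theorem of \cite{CM}.

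A bigraded description of modular vector fields of coupling Poisson structures is due to Pedroza, Velasco-Barreras and Vorobiev \cite{PVV}. They use it to detect unimodularity. We use a similar reduction to the transverse structure in the opposite situation, where unimodularity fails along every singular leaf. The space $\aff(n)^*$ consists of an open part, which is a coupling with fiber $\aff(n-1)^*$, and a closed part, along which a Hamiltonian flow expands the normal volume. These two facts imply that the singular leaves carry no Poisson cohomology with coefficients in modules supported on them (Proposition \ref{prop:vanishing}). It follows that the Euler operator is null-homotopic through a differential operator with polynomial coefficients (Theorem \ref{thm:homotopy}). Such an identity applies to smooth functions and gives tame estimates directly, so the Levi factor is never linearized separately.

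Several ingredients come from earlier work. The complex of modules over differential operators, holonomicity, and their relation with the modular vector field are due to Pym and Schedler \cite{PS}. Matviichuk, Pym and Schedler \cite{MPS} proved that $\aff(n,\C)^*$ is holonomic. Section \ref{sec:coupling} is a direct proof of the precise form of that result which we need. The passage from $\aff(n)$ to $\aff(n-1)$ is classical in the study of coadjoint orbits \cite{Ra}, and the iteration follows the pattern of \cite{Co85,MoZu,Ma14}. What is new is the passage from this algebraic information to smooth normal forms.

Section \ref{sec:prelim} fixes the notation for Poisson complexes and coupling structures. In Section \ref{sec:coupling} we decompose $\aff(n)^*$ and prove the vanishing result. Section \ref{sec:homotopy} contains the homotopy formula and its estimates, and Section \ref{sec:NM} the iteration. The linearization criteria are deduced in Section \ref{sec:criteria} and are extended to neighborhoods of symplectic leaves in Section \ref{sec:leaf}.

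\section{Preliminaries: Poisson Complexes with Coefficients}\label{sec:prelim}

\paragraph{Modular Vector Fields.} We write $X_f=\{f,\cdot\}$ for the Hamiltonian vector field of $f$. The modular vector field relative to a volume form $\Omega$ is the derivation $Z(f)=\operatorname{div}^{\Omega}X_f$. The linear Poisson structure on $\g^*$ is denoted by $\Lambda$. For a constant volume form, its modular vector field is given by $Z(x)=\operatorname{tr}\operatorname{ad}_x$, where $x\in\g$.

A coupling Poisson structure $\Pi$ on a fibered manifold is described by geometric data $(\gamma,\sigma,P)$: a connection, a horizontal 2-form and a vertical Poisson tensor \cite{Vo}. Let $\tau$ be a fiber-wise volume form, and let $2l$ be the dimension of the base. By \cite{PVV}, the modular vector field relative to $\sigma^l\wedge\tau_\gamma$ has the bigraded components
\begin{equation}\label{eq:PVV}
Z_{1,0}=-\Pi^\sharp(\theta^\gamma_\tau),\qquad Z_{0,1}=Z^\tau_P .
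\end{equation}
Here $\theta^\gamma_\tau$ is the divergence form of the connection and $Z_P^\tau$ is the fiber-wise modular vector field. Hence $Z$ is tangent to a symplectic leaf of $\Pi$ exactly where $Z^\tau_P$ is tangent to the corresponding leaf of $P$.

\paragraph{Coefficients.} Let $A$ be a polynomial ring over $\R$ or $\C$, or its localization at one element, equipped with a Poisson bracket. Let $D_A$ be the ring of differential operators of $A$. For a left $D_A$-module $N$, let $C^p(A,N)$ be the space of alternating maps $\xi:A^p\to N$ which are derivations in each argument. The differential is
\begin{align*}
(\dd\xi)(f_0,\dots,f_p)={}&\sum_i(-1)^iX_{f_i}\,\xi(f_0,\dots,\widehat{f_i},\dots,f_p)\\
&+\sum_{i<j}(-1)^{i+j}\xi(\{f_i,f_j\},f_0,\dots,\widehat{f_i},\dots,\widehat{f_j},\dots,f_p).
\end{align*}
A cochain is determined by its values on a system of coordinates, and these values are arbitrary. So $N\mapsto C^\bullet(A,N)$ is an exact functor. If $g\in A$ acts invertibly on $N$, then $N$ is a module over $D_{A[g^{-1}]}$, and $C^\bullet(A,N)=C^\bullet(A[g^{-1}],N)$. We call $N$ \emph{$g$-torsion} if each of its elements is killed by a power of $g$.

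Now let $A$ be the ring of polynomials on $\g^*$, so that $D=D_A$ is a Weyl algebra. Then $C^\bullet(A,N)$ is the Chevalley--Eilenberg complex
\[
C^\bullet(\g,N)=\wedge^\bullet\g^*\otimes N,
\]
where $x\in\g$ acts on $N$ by $X_x$. If $N$ consists of smooth functions, this is the complex of multivector fields. Its differential agrees with $[\Lambda,\cdot]$ up to signs which depend only on the degree. For $N=D$ we obtain a bounded complex
\[
K=C^\bullet(\g,D)
\]
of free right $D$-modules of finite rank. The $D$-linear maps $K^p\to K^{p'}$ are exactly the differential operators with polynomial coefficients from $p$-vector fields to $p'$-vector fields.

\paragraph{The Euler Operator.} Let $E$ be the Euler vector field of $\g^*$, and let $\E=1\otimes E$ act on $\wedge^\bullet\g^*\otimes N$. The vector fields $X_x$ are linear, so they commute with $E$, and $\E$ commutes with $\dd$. By a \emph{homotopy formula} for $\g$ we mean an identity
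\begin{equation}\label{eq:formula}
b(\E)=\dd h+h\dd ,
\end{equation}
where $b$ is a nonzero real polynomial and $h:K^\bullet\to K^{\bullet-1}$ is $D$-linear.

We make three remarks on this definition. First, grade $D$ by giving degree $1$ to the coordinates and degree $-1$ to the partial derivatives. Since $\dd$ and $\E$ have degree zero, we may replace $h$ by its component of degree zero, and we always do so. Then $h$ commutes with $\E$ and does not decrease the order of vanishing at the origin. Second, if $\g$ is real, the real part of a solution $h$ for $\g\otimes\C$ is a solution for $\g$. Third, changing the signs of the components of $\dd$ only changes the signs of the components of $h$. So on multivector fields we may take $\dd=[\Lambda,\cdot]$.

\section{The Coupling Decomposition of $\aff(n)^*$}\label{sec:coupling}

In this section the ground field is $\C$ and $\g=\aff(n,\C)$. The polynomial ring $A$ has coordinates $a_{ij}$ and $v_i$, for $1\leq i,j\leq n$, with
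\[
\{a_{ij},a_{kl}\}=\delta_{jk}a_{il}-\delta_{il}a_{kj},\qquad \{a_{ij},v_k\}=\delta_{jk}v_i,\qquad\{v_i,v_j\}=0 .
\]
Let $f_n\in A$ be the Pfaffian of the matrix of brackets of these coordinates, and put $f_0=1$. The singular symplectic leaves fill the zero set of $f_n$.

\paragraph{The Open Part.} On the set $v_n\neq0$, define
\[
p_j=\frac{a_{nj}}{v_n},\qquad c_{ij}=a_{ij}-v_ip_j,\qquad w_i=\sum_{j=1}^nc_{ij}v_j .
\]
Note that $c_{nj}=0$ and $w_n=0$.

\begin{lemma}\label{lem:product}
The functions $v_j,p_j$ $(j\leq n)$ and $c_{ij},w_i$ $(i,j<n)$ are coordinates on the set $v_n\neq0$. They identify it with the Poisson product of an open subset of the symplectic space $\C^{2n}$ and $\aff(n-1,\C)^*$. In particular, $f_n$ is the product of $f_{n-1}(c,w)$ and a unit of $A[v_n^{-1}]$, and $f_n\neq0$.
\end{lemma}

\begin{proof}
We have $a_{ij}=c_{ij}+v_ip_j$ and $c_{in}=v_n^{-1}(w_i-\sum_{j<n}c_{ij}v_j)$. So the $n^2+n$ listed functions, together with $v_n^{-1}$, generate $A[v_n^{-1}]$. Hence they are coordinates.

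Clearly $\{p_j,v_k\}=\delta_{jk}$ and $\{c_{ij},v_k\}=0$. For all values of the indices, the Leibniz rule gives successively
\begin{align}
\{a_{ij},p_k\}&=\delta_{jn}\,c_{ik}/v_n-\delta_{ik}p_j,\label{eq:br1}\\
\{a_{ij},c_{kl}\}&=\delta_{jk}c_{il}-\delta_{il}c_{kj}-\delta_{jn}\,v_kc_{il}/v_n,\label{eq:br2}\\
\{a_{ij},w_k\}&=\delta_{jk}w_i-\delta_{jn}\,v_kw_i/v_n.\label{eq:br3}
\end{align}
Put $i=n$ and recall that $a_{nj}=v_np_j$. Then \eqref{eq:br1} gives $\{p_j,p_k\}=0$. Also, \eqref{eq:br2} and \eqref{eq:br3} show that $w_k$, and $c_{kl}$ for $l<n$, commute with all $a_{nj}$. These functions commute with all $v_j$, and hence with all $p_j$. Therefore their brackets with $c_{ij}$ and with $a_{ij}$ coincide. For indices less than $n$, we conclude that
\[
\{c_{ij},c_{kl}\}=\delta_{jk}c_{il}-\delta_{il}c_{kj},\qquad\{c_{ij},w_k\}=\delta_{jk}w_i ,
\]
and that
\[
\{w_i,w_k\}=\sum_{j=1}^nv_j\{a_{ij},w_k\}=v_kw_i-v_kw_i=0 .
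\]
These are the relations of $\aff(n-1,\C)$. Finally, a change of coordinates multiplies the Pfaffian by the Jacobian determinant, which is a unit. That $f_n\neq0$ follows by induction.
\end{proof}

After a permutation of the indices, the lemma applies to each set $v_i\neq0$.

\paragraph{The Closed Part.} Put $z=a_{11}+\dots+a_{nn}$. Then
\[
X_z=\sum_iv_i\frac{\partial}{\partial v_i},\qquad Z(z)=\operatorname{div}X_z=n .
\]
Thus $z$ is a Casimir function of the Poisson submanifold $\{v=0\}$, and the modular vector field is transverse to its level sets. The number $Z(z)$ is the spectral gap in the next lemma.

\begin{lemma}\label{lem:closed}
If a left $D$-module $N$ is $v_i$-torsion for every $i$, then $C^\bullet(\g,N)$ is acyclic.
\end{lemma}

\begin{proof}
Put $\vartheta_i=v_i\,\partial/\partial v_i$. In the Weyl algebra,
\[
\Big(\frac{\partial}{\partial v_i}\Big)^kv_i^k=(\vartheta_i+1)(\vartheta_i+2)\cdots(\vartheta_i+k).
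\]
So each $\vartheta_i$ is diagonalizable on $N$, with negative integer eigenvalues. These operators commute. Hence $X_z$ is diagonalizable on $N$, with integer eigenvalues at most $-n$.

The operator $\operatorname{ad}_z$ is diagonalizable on $\g$ with eigenvalues $0$ and $1$. So $z$ acts on $\wedge^\bullet\g^*$ with nonpositive integer eigenvalues. Therefore the action of $z$ on $\wedge^\bullet\g^*\otimes N$ is invertible. By Cartan's formula this action equals $\dd\mathbf{i}_z+\mathbf{i}_z\dd$, so the complex is acyclic.
\end{proof}

Combining the two parts, we obtain the following fact.

\begin{proposition}\label{prop:vanishing}
If a left $D$-module $N$ is $f_n$-torsion, then $C^\bullet(\aff(n,\C),N)$ is acyclic.
\end{proposition}

\begin{proof}
We use induction on $n$. For $n=0$, an $f_0$-torsion module is zero.

Suppose first that some $v_i$ acts invertibly on $N$, say $v_n$. We compute $C^\bullet(A[v_n^{-1}],N)$ in the coordinates of Lemma \ref{lem:product}. The brackets among the $v_j$ and $p_j$ are constant, so this complex is the Chevalley--Eilenberg complex of the direct sum of the abelian Lie algebra $\C^{2n}$ and $\aff(n-1,\C)$. It is bigraded,
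\[
C^{p,q}=\wedge^p(\C^{2n})^*\otimes C^q(\aff(n-1,\C),N),\qquad \dd=\dd_{1,0}+\dd_{0,1},
\]
and $\dd_{0,1}$ is, up to sign, the differential of the second factor. Here $N$ is regarded as a module over the Weyl algebra in the variables $(c,w)$. By Lemma \ref{lem:product}, it is $f_{n-1}$-torsion. So $\dd_{0,1}$ is exact by induction. The double complex is bounded, and hence its total complex is acyclic.

For $0\leq i\leq n$, let $(\mathrm{S}_i)$ be the assertion of the proposition for those $N$ which are also $v_j$-torsion for all $j\leq i$. Lemma \ref{lem:closed} gives $(\mathrm{S}_n)$, and we want $(\mathrm{S}_0)$. Assume $(\mathrm{S}_i)$, and let $N$ satisfy the hypotheses of $(\mathrm{S}_{i-1})$. Consider the exact sequence of $D$-modules
\[
0\to N'\to N\to N[v_i^{-1}]\to N''\to0 .
\]
All its terms satisfy the hypotheses of $(\mathrm{S}_{i-1})$, and $N'$ and $N''$ are moreover $v_i$-torsion. Their complexes are acyclic by $(\mathrm{S}_i)$. The complex of $N[v_i^{-1}]$ is acyclic by the preceding paragraph. Since the functor is exact, $C^\bullet(\g,N)$ is acyclic. This proves $(\mathrm{S}_{i-1})$.
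\end{proof}

\begin{remark}
The same induction, applied to \eqref{eq:PVV}, shows that the modular vector field of $\aff(n)^*$ is nowhere tangent to a singular leaf. Proposition \ref{prop:vanishing} is the cohomological counterpart of this transversality.
\end{remark}

\section{Homotopy Formulas}\label{sec:homotopy}

On an open symplectic leaf, the Euler operator is a Lie derivative and is therefore null-homotopic. The homotopy has poles along the singular leaves. We now show that the poles can be removed at the cost of raising the order of the operator.

\begin{theorem}\label{thm:homotopy}
Let $\g$ be of affine type. Then there is a differential operator $h$ with polynomial coefficients such that
\begin{equation}\label{eq:main}
\E=\dd h+h\dd .
\end{equation}
\end{theorem}

\begin{proof}
It suffices to treat $\g\otimes\C$, which is a direct sum of algebras $\aff(n,\C)$. The complex $K$ of a direct sum is the tensor product of the complexes of the summands, and its Euler operator is the sum of their Euler operators. Homotopies for the summands add up, with the usual Koszul signs. So let $\g=\aff(n,\C)$ and $f=f_n$.

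Let $D_f=D_{A[f^{-1}]}$, regarded as a $D$-bimodule, and let $K_f=C^\bullet(\g,D_f)$. The left $D$-module $D_f/D$ is $f$-torsion. By Proposition \ref{prop:vanishing}, the inclusion
\[
\jmath:K\to K_f
\]
is a quasi-isomorphism of complexes of right $D$-modules.

Where $f\neq0$, the Hamiltonian vector fields of a basis of $\g$ form a frame. So the map which sends a $p$-form $\beta$ to the cochain $(x_1,\dots,x_p)\mapsto\beta(X_{x_1},\dots,X_{x_p})$ identifies the de Rham complex of $A[f^{-1}]$ with coefficients in $D_f$ with $K_f$. Since $[E,X_x]=0$, the Lie derivative $\Lie_E$ corresponds to $\E$. By Cartan's formula, $\E=\dd\mathbf{i}_E+\mathbf{i}_E\dd$ on $K_f$, and $\mathbf{i}_E$ is right $D$-linear.

It follows that $\jmath\circ\E=\E\circ\jmath$ is null-homotopic. Since $K$ is a bounded complex of free modules, composition with the quasi-isomorphism $\jmath$ is bijective on homotopy classes of chain maps with source $K$. Hence $\E:K\to K$ is null-homotopic.
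\end{proof}

\begin{example}
Let $n=1$, so that $\{a,v\}=v$ and $Z=\partial/\partial a$. Then $E=X_a+aZ$. For a function $g$, the vector field $W=\dd g=\{\cdot,g\}$ satisfies $W(a)=X_ag$ and $\operatorname{div}W=-Z(g)$. So \eqref{eq:main} holds on functions with
\[
h(W)=W(a)-a\operatorname{div}W .
\]
The part of $E$ which is transverse to the singular leaves is thus recovered as a divergence.
\end{example}

\begin{remark}
No nonzero unimodular Lie algebra satisfies \eqref{eq:main}. For such an algebra, the delta function $\delta$ at the origin is a $0$-cocycle, whereas $\E\delta=-(\dim\g)\,\delta\neq0$.
\end{remark}

\paragraph{Holonomic Linear Parts.} Following \cite{PS}, we say that $\g^*$ is \emph{holonomic} if the cohomology modules of the complex $K$ of $\g\otimes\C$ are holonomic over the Weyl algebra.

\begin{proposition}\label{prop:holonomic}
If $\g^*$ is holonomic, then $\g$ admits a homotopy formula \eqref{eq:formula}.
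\end{proposition}

\begin{proof}
A holonomic module over a complex Weyl algebra has finite length, and its simple subquotients have only scalar endomorphisms. So its endomorphism algebra is finite-dimensional. Hence there is a nonzero polynomial $b_0$ such that $b_0(\E)$ is zero on $H^\bullet(K)$. After multiplying by the conjugate polynomial, we may take $b_0$ real.

The cohomology of $K$ lies in degrees $0,\dots,\dim\g$. By induction on the canonical truncations, $b_0(\E)^{\dim\g+1}$ is zero in the derived category. Since $K$ is a bounded complex of free modules, this map is null-homotopic.
\end{proof}

\paragraph{Tame Estimates.} Now let $\g$ be real, and fix Euclidean coordinates on $\g^*$. For $1\leq r\leq2$, let $B_r$ be the closed ball of radius $r$. We denote by $\|\cdot\|_k$ the $C^k$-norm on the ball where an object is defined, taken as the maximum of the sup-norms of the partial derivatives of order at most $k$. All constants below are independent of $r$. Let $\X^p_m(B_r)$ be the space of smooth $p$-vector fields on $B_r$ whose coefficients are $O(|x|^m)$ at the origin. These spaces form a subcomplex.

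\begin{lemma}\label{lem:tame}
Suppose that \eqref{eq:formula} holds, and let $m\geq1$ be an integer larger than the real parts of all roots of $b$. Then there are an integer $s\geq 0$ and linear operators $\Hop:\X^p_m(B_r)\to\X^{p-1}_m(B_r)$ such that
\begin{equation}\label{eq:tame}
\dd\Hop+\Hop\dd=\operatorname{Id},\qquad\|\Hop u\|_k\leq C_k\|u\|_{k+s}\quad\text{for all }k\geq0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\operatorname{Re}\lambda<m$. On complex-valued functions which are $O(|x|^m)$, the operator $E-\lambda$ has the two-sided inverse
\[
(T_\lambda u)(x)=\int_0^1t^{-\lambda-1}u(tx)\,dt .
\]
Its derivatives are $\partial^\alpha T_\lambda u(x)=\int_0^1t^{|\alpha|-\lambda-1}(\partial^\alpha u)(tx)\,dt$. For $|\alpha|<m$ we have $|(\partial^\alpha u)(tx)|\leq Ct^{m-|\alpha|}\|u\|_m$. Hence all these integrals converge, and $\|T_\lambda u\|_k\leq C_k\|u\|_k$ for $k\geq m$.

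So $b(\E)$ is invertible on $\X^\bullet_m(B_r)$, and its inverse satisfies the same estimate. The inverse commutes with $\dd$ and $h$ because $\E$ does. Take $\Hop=h\,b(\E)^{-1}$, and let $s$ be $m$ plus the order of $h$.
\end{proof}

The formula for $\Hop$ also makes sense on open balls centered at the origin and on all of $\g^*$. For an algebra of affine type we can take $m=1$, which gives the following.

\begin{corollary}\label{cor:cohomology}
If $\g$ is of affine type, then evaluation at the origin is an isomorphism from the smooth Poisson cohomology of $\g^*$ onto $H^\bullet(\g,\R)$. In particular, for $\g=\aff(n,\R)$ the first Poisson cohomology is spanned by the modular class, and the second one vanishes.
\end{corollary}

\begin{proof}
Evaluation is a surjective chain map onto $C^\bullet(\g,\R)$. Its kernel is acyclic by Theorem \ref{thm:homotopy} and Lemma \ref{lem:tame}. For $\aff(n,\R)$, only the cochains of weight zero under $z$ contribute to $H^\bullet(\g,\R)$. This gives $H^\bullet(\mathfrak{gl}(n,\R),\R)$, an exterior algebra on generators of degrees $1,3,\dots,2n-1$, the first of which is the trace.
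\end{proof}

\section{The Nash--Moser Iteration}\label{sec:NM}

The operator $\Hop$ loses derivatives, so we combine Newton's method with smoothing. Throughout this section, we assume the hypotheses of Lemma \ref{lem:tame} with $m\geq2$, and we put
\[
\kappa=m+s,\qquad q=s+2 .
\]

\paragraph{Standard Inequalities.} We use the following facts about $C^k$-norms on balls \cite{Co85,Ha,Ma14}.

\begin{itemize}
\item[(i)] The product inequality $\|uu'\|_k\leq C_k(\|u\|_k\|u'\|_0+\|u\|_0\|u'\|_k)$ holds. So does the interpolation inequality $\|u\|_k\leq C\|u\|_j^{1-\theta}\|u\|_{j'}^{\theta}$, where $k=(1-\theta)j+\theta j'$ and $0\leq\theta\leq1$.

\item[(ii)] For $t\geq1$ there are linear operators $S_t$ on $\X^p_m(B_r)$ such that, for $m\leq j\leq k$,
\[
\|S_tu\|_k\leq C_kt^{k-j}\|u\|_j,\qquad\|u-S_tu\|_j\leq C_kt^{j-k}\|u\|_k .
\]

\item[(iii)] Let $1\leq r'<r\leq2$, and let $X$ be a vector field on $B_r$ with $\|X\|_1\leq r-r'$. Then its flow $\phi_\tau:B_{r'}\to B_r$ is defined for $0\leq\tau\leq1$. For every multivector field $W$ on $B_r$,
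\[
\|\phi_\tau-\operatorname{id}\|_k\leq C_k\|X\|_k,\qquad\|\phi_\tau^*W\|_k\leq C_k\big(\|W\|_k+\|W\|_1\|X\|_{k+1}\big).
\]
\end{itemize}

The usual smoothing operators $S^0_t$ do not preserve the order of vanishing. To obtain (ii), put $S_t=(1-J)S_t^0$, where $J$ takes the Taylor polynomial of degree less than $m$ at the origin. The operator $1-J$ is bounded in $C^k$ for $k\geq m$, and $u-S_tu=(1-J)(u-S^0_tu)$ when $Ju=0$. So the estimates carry over.

\paragraph{One Step.} Let $\Lambda+u$ be a Poisson structure on $B_r$, with $u\in\X^2_m(B_r)$. For $t\geq1$, put
\[
Y=\Hop u,\qquad X=S_tY .
\]
By (ii) and \eqref{eq:tame},
\begin{equation}\label{eq:N1}
\|X\|_{k+2}\leq C_kt^{q}\|Y\|_{k-s}\leq M_kt^q\|u\|_k\qquad(k\geq\kappa),
\end{equation}
for some constants $M_k\geq1$.

\begin{lemma}\label{lem:step}
Let $1\leq r'<r$, and assume that $M_\kappa t^q\|u\|_\kappa\leq r-r'$. Then the flow $\phi_\tau:B_{r'}\to B_r$ of $X$ is defined for $0\leq\tau\leq1$. The bivector field $u_+=\phi_1^*(\Lambda+u)-\Lambda$ belongs to $\X^2_m(B_{r'})$, and
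\begin{align}
\|u_+\|_k&\leq C_k\,t^q\|u\|_k&&(k\geq\kappa),\label{eq:N2}\\
\|u_+\|_\kappa&\leq C_\ell\big(t^{2q}\|u\|_\kappa^2+t^{\kappa+q-\ell}\|u\|_\ell\big)&&(\ell\geq\kappa+q).\label{eq:N3}
\end{align}
\end{lemma}

\begin{proof}
The hypothesis and \eqref{eq:N1} give $t^q\|u\|_\kappa\leq1$ and $\|X\|_{\kappa+2}\leq r-r'\leq1$. So the flow exists, and it fixes the origin. We have
\[
u_+=\phi_1^*u+\int_0^1\phi_\tau^*\Lie_X\Lambda\,d\tau ,
\]
and both terms are $O(|x|^m)$. By (iii), $\|u_+\|_k\leq C_k(\|u\|_k+\|X\|_{k+1})$. Together with \eqref{eq:N1}, this proves \eqref{eq:N2}.

The Jacobi identity for $\Lambda+u$ reads $\dd u=-\frac12[u,u]$. So \eqref{eq:tame} gives $u-\dd Y=-\frac12\Hop[u,u]$. Since $\Lie_X\Lambda=-\dd X$, Taylor's formula in $\tau$ yields
\begin{equation}\label{eq:three}
u_+=-\tfrac12\Hop[u,u]+\dd(Y-S_tY)+\int_0^1\phi_\tau^*\Lie_X\big(u+(1-\tau)\Lie_X\Lambda\big)\,d\tau .
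\end{equation}
Put $R=t^q\|u\|_\kappa+t^{\kappa+q-\ell}\|u\|_\ell$. Writing $u=S_tu+(u-S_tu)$ and using (ii), we get $\|u\|_{\kappa+q}\leq C_\ell R$. The $C^\kappa$-norms of the three terms of \eqref{eq:three} are then bounded, respectively, by
\begin{align*}
C\|u\|_1\|u\|_{\kappa+s+1}&\leq C_\ell\|u\|_\kappa R,\\
C\|Y-S_tY\|_{\kappa+2}&\leq C_\ell\,t^{\kappa+q-\ell}\|Y\|_{\ell-s}\leq C_\ell'\,t^{\kappa+q-\ell}\|u\|_\ell,\\
C\|X\|_{\kappa+2}\big(\|u\|_{\kappa+1}+\|X\|_{\kappa+2}\big)&\leq C_\ell\,t^q\|u\|_\kappa R .
\end{align*}
Since $t^q\|u\|_\kappa\leq1$, we have $t^q\|u\|_\kappa R\leq t^{2q}\|u\|_\kappa^2+t^{\kappa+q-\ell}\|u\|_\ell$. This proves \eqref{eq:N3}.
\end{proof}

\paragraph{Convergence.} Fix
\[
\mu=4q+2,\qquad\nu=2q+2,\qquad\ell=\kappa+9q+6 .
\]

\begin{proposition}\label{prop:NM}
There is $\varepsilon>0$ with the following property. Let $\Pi=\Lambda+u_0$ be a Poisson structure on $B_2$, with $u_0\in\X^2_m(B_2)$ and $\|u_0\|_\ell\leq\varepsilon$. Then there is a smooth Poisson map $\Phi:(B_1,\Lambda)\to(B_2,\Pi)$ with $\Phi(0)=0$ and $d_0\Phi=\operatorname{Id}$.
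\end{proposition}

\begin{proof}
Put $r_j=1+2^{-j}$ and $t_{j+1}=t_j^{3/2}$. Choose $t_0>1$ so large that $t_0\geq2C_\ell$, for the constants $C_\ell$ in \eqref{eq:N2} and \eqref{eq:N3}, and that $M_\kappa t_j^{q-\mu}\leq2^{-j-1}$ for all $j$. Let $\varepsilon=t_0^{-\mu}$.

We construct inductively $u_j\in\X^2_m(B_{r_j})$ such that $\Lambda+u_j$ is Poisson and
\begin{equation}\label{eq:induction}
\|u_j\|_\kappa\leq t_j^{-\mu},\qquad\|u_j\|_\ell\leq t_j^{\nu} .
\end{equation}
This holds for $j=0$. If it holds for $j$, then Lemma \ref{lem:step} applies with $t=t_j$, $r=r_j$ and $r'=r_{j+1}$. It gives a vector field $X_j$, its time-one map $\psi_j$, and $u_{j+1}=\psi_j^*(\Lambda+u_j)-\Lambda$. Moreover,
\[
\|u_{j+1}\|_\kappa\leq2C_\ell t_j^{-6q-4}\leq t_j^{-6q-3}=t_{j+1}^{-\mu},\qquad
\|u_{j+1}\|_\ell\leq C_\ell t_j^{3q+2}\leq t_j^{3q+3}=t_{j+1}^{\nu}.
\]
This completes the induction.

Now fix any $k\geq\kappa$. By \eqref{eq:N2}, the sequence $t_j^{-\nu}\|u_j\|_k$ is nonincreasing as soon as $t_j\geq C_k$, and hence it is bounded. Interpolating between the orders $\kappa$ and $3k-2\kappa$, we obtain
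\[
\|u_j\|_k\leq C\,t_j^{-2\mu/3+\nu/3}\leq C\,t_j^{-2q},
\]
with $C$ independent of $j$. By \eqref{eq:N1} and (iii), it follows that $\sum_j\|\psi_j-\operatorname{id}\|_k<\infty$ for every $k$.

Let $\Phi_j=\psi_0\circ\dots\circ\psi_{j-1}:B_{r_j}\to B_2$. This is a Poisson map from $\Lambda+u_j$ to $\Pi$. Once $\|\psi_j-\operatorname{id}\|_k\leq1$, the chain rule gives
\[
\|\Phi_{j+1}\|_k\leq\big(1+C_k\|\psi_j-\operatorname{id}\|_k\big)\|\Phi_j\|_k .
\]
So $(\Phi_j)$ is bounded in every $C^k$-norm. On $B_1$ we also have $\|\Phi_{j+1}-\Phi_j\|_0\leq C\|\psi_j-\operatorname{id}\|_0$. By interpolation, $\Phi_j$ converges in $C^\infty(B_1)$ to a map $\Phi$. Since $u_j\to0$, this is a Poisson map from $\Lambda$ to $\Pi$. Each $X_j$ is $O(|x|^2)$, so $\Phi(0)=0$ and $d_0\Phi=\operatorname{Id}$.
\end{proof}

\section{Linearization Criteria}\label{sec:criteria}

The smallness hypothesis of Proposition \ref{prop:NM} can always be achieved by rescaling.

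\begin{lemma}\label{lem:rescale}
Suppose that $\g$ admits a homotopy formula \eqref{eq:formula}, and let $m\geq2$ be an integer larger than the real parts of the roots of $b$. Let $\Pi$ be a smooth Poisson structure near $0\in\g^*$ with $\Pi-\Lambda=O(|x|^m)$. Then there is a local diffeomorphism $\Psi$, fixing $0$ and tangent to the identity there, such that $\Psi^*\Pi=\Lambda$.
\end{lemma}

\begin{proof}
Let $\rho_\lambda(x)=\lambda x$ and $\Pi_\lambda=\lambda\,\rho_\lambda^*\Pi$. This is a Poisson structure, with coefficients $\lambda^{-1}\Pi^{ij}(\lambda x)$. As $\lambda\to0$, it converges to $\Lambda$ in $C^\infty(B_2)$, and $\Pi_\lambda-\Lambda\in\X^2_m(B_2)$. For small $\lambda>0$, Proposition \ref{prop:NM} gives a map $\Phi$ with $\Phi^*\Pi_\lambda=\Lambda$ near $0$. Since $\lambda\rho_\lambda^*\Lambda=\Lambda$, we can take $\Psi=\rho_\lambda\circ\Phi\circ\rho_\lambda^{-1}$.
\end{proof}

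\begin{theorem}\label{thm:main}
Let $\Pi$ be a smooth Poisson structure which vanishes at a point $x$, and suppose that the isotropy algebra $\g$ at $x$ is of affine type. Then a neighborhood of $x$ is Poisson diffeomorphic to a neighborhood of the origin in $(\g^*,\Lambda)$, by a map which sends $x$ to $0$. In particular, $\aff(n,\R)$ and $\aff(n,\C)$ are smoothly nondegenerate for every $n\geq1$.
\end{theorem}

\begin{proof}
In any coordinates centered at $x$, we have $\Pi-\Lambda=O(|x|^2)$. By Theorem \ref{thm:homotopy}, a homotopy formula holds with a polynomial $b$ whose only root is $0$. Apply Lemma \ref{lem:rescale} with $m=2$.
\end{proof}

For $n\geq2$, the Levi factor $\mathfrak{sl}(n,\R)$ of $\aff(n,\R)$ is smoothly degenerate \cite{We83,We87}. So smooth nondegeneracy is not inherited by Levi factors, and it puts no bound on their real rank.

The same argument gives a criterion for arbitrary holonomic linear parts.

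\begin{theorem}\label{thm:holonomic}
Let $\g$ be a real Lie algebra such that $\g^*$ is holonomic. Then there is an integer $m$ such that every smooth Poisson structure $\Pi$ with $\Pi-\Lambda=O(|x|^m)$ is smoothly linearizable at the origin. Consequently, a smooth Poisson structure with linear part $\Lambda$ is smoothly linearizable if and only if it is formally linearizable.
\end{theorem}

\begin{proof}
The first assertion follows from Proposition \ref{prop:holonomic} and Lemma \ref{lem:rescale}. If $\Pi$ is formally linearizable, then a truncation of the formal change of coordinates makes $\Pi-\Lambda=O(|x|^m)$. The converse is obtained by taking Taylor series.
\end{proof}

\section{Neighborhoods of a Symplectic Leaf}\label{sec:leaf}

Let $S$ be an embedded symplectic leaf of a smooth Poisson manifold $(M,\Pi)$. In a small tubular neighborhood of $S$, the structure $\Pi$ is a coupling, with geometric data $(\gamma,\sigma,P)$. Replace $\gamma$ and $P$ by their fiber-wise linear parts, and $\sigma$ by its fiber-wise affine part. The result is a Poisson structure near $S$, called the \emph{linearized coupling model} \cite{Vo}. It depends, up to isomorphism, only on the first jet of $\Pi$ along $S$.

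Let $\mathcal{J}^p$ be the sheaf on $S$ of germs of $p$-vector fields of $M$ which vanish at the points of $S$. The differential $[\Pi,\cdot]$ makes $\mathcal{J}^\bullet$ a complex. Its global sections are the germs along $S$ of multivector fields vanishing on $S$. We denote their cohomology by $H^\bullet_\Pi(M,S)_S$.

We use the following result of Crainic and M\u{a}rcu\c{t}, which is the Moser path step of \cite{CM}: \emph{if $S$ is an embedded symplectic leaf and $H^2_\Pi(M,S)_S=0$, then $\Pi$ is Poisson diffeomorphic around $S$ to its linearized coupling model.}

\begin{theorem}\label{thm:leaf}
Let $S$ be an embedded symplectic leaf of $(M,\Pi)$ whose isotropy algebra $\g$ is of affine type. Then $H^p_\Pi(M,S)_S=0$ for all $p$, and $\Pi$ is Poisson diffeomorphic around $S$ to its linearized coupling model.
\end{theorem}

\begin{proof}
Let $x\in S$. By Weinstein's splitting theorem \cite{We83} and Theorem \ref{thm:main}, the point $x$ has a basis of neighborhoods which are Poisson products $O\times B$. Here $O$ is a Darboux chart of $S$, and $B$ is an open ball centered at the origin of $\g^*$. Since $S$ is embedded, we may assume that it meets such a neighborhood in $O\times\{0\}$.

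The multivector fields on $O\times B$ are bigraded by their degrees $(p,p')$ along $O$ and $B$. The differential splits as $\dd_{1,0}+\dd_{0,1}$. The first term involves only the variables and directions of $O$, and the second one is $(-1)^p[\Lambda,\cdot]$, acting along $B$.

Take the operator $\Hop$ of Lemma \ref{lem:tame} with $m=1$. Let $(-1)^p\Hop$ act along $B$ on fields of bidegree $(p,p')$ which vanish on $O\times\{0\}$, with the points of $O$ as parameters. The explicit formula for $\Hop$ shows that the result is smooth and vanishes on $O\times\{0\}$. This operator anticommutes with $\dd_{1,0}$, and its anticommutator with $\dd_{0,1}$ is the identity. So it is a contracting homotopy for the total differential.

Thus $\mathcal{J}^\bullet$ is a bounded exact complex of fine sheaves on $S$, and its complex of global sections is exact. This is the first assertion. The second one follows from the result of \cite{CM} stated above.
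\end{proof}

The quotient by $\mathcal{J}^\bullet$ is the cochain complex of the transitive Lie algebroid $T^*M|_S$. This gives the following consequence.

\begin{corollary}
Under the hypotheses of Theorem \ref{thm:leaf}, restriction to $S$ is an isomorphism from the Poisson cohomology of the germ of $M$ along $S$ onto the Lie algebroid cohomology $H^\bullet(T^*M|_S)$.
\end{corollary}

\end{document}
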